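\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\D}{{\mathcal D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Einstein--Skyrme black holes]{Long time dynamics and stable hair for Einstein--Skyrme black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spherically symmetric Einstein--Skyrme system outside a marginally trapped sphere. Two questions are addressed: the final state of large solutions, and the existence and stability of black holes with hair. Under a lower bound on the initial horizon radius, which excludes degenerate horizons, we prove that every regular solution of finite mass is global and converges to a static black hole. For large horizons the limit is Schwarzschild. For small horizons the mass at fixed horizon area has local minimizers with a nontrivial Skyrme field, and we prove that they are nonlinearly asymptotically stable in spherical symmetry. We also show that a black hole with hair can form from data with a regular center and no trapped spheres.
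\end{abstract}

\maketitle

This paper concerns the final state of black holes for the Einstein--Skyrme system in spherical symmetry. The unknowns are a metric
$$g=-e^{2\beta}A\,dv^2+2e^{\beta}\,dv\,dr+r^2d\Omega^2,\qquad A=1-\frac{2m}{r},$$
and an $SU(2)$-valued field of hedgehog form, described by an angle $F$. The real functions $\beta,m,F$ depend on $(v,r)$. Set
$$a=r^2+2\sin^2F,\qquad U=\sin^2F+\frac{\sin^4F}{2r^2},\qquad L=2e^{-\beta}\partial_v+A\partial_r,$$
and let $\zeta=\sqrt a\,F_r$ and $\theta=\sqrt a\,LF$. The null vector $L$ is outgoing and $-\partial_r$ is ingoing. With a coupling constant $\alpha>0$, the Einstein equations are
\begin{equation}\label{ein}
\beta_r=\frac{\alpha\zeta^2}{r},\qquad m_r=\alpha\Big(\frac12A\zeta^2+U\Big),\qquad Lm=\alpha\Big(\frac12\theta^2+AU\Big).
\end{equation}
The Skyrme equation is $\nabla^i(a\nabla_iF)=\frac12a_F\nabla^iF\nabla_iF+U_F$, where $\nabla$ refers to the $(v,r)$ part of $g$. It takes either of the forms
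\begin{equation}\label{sky}
\theta_r+\beta_r\theta=f-bA\zeta,\qquad L\zeta+\kappa\zeta=f-b\theta,
\end{equation}
where
$$b=\frac ra,\qquad f=\frac{U_F}{\sqrt a},\qquad \kappa=\frac{1-A-2\alpha U}{r}.$$
As usual, the angular Einstein equation follows from the Bianchi identity. By a solution we mean that $F,\beta,A,\theta,\zeta$ are locally Lipschitz and that these relations hold almost everywhere.
\\

The no-hair conjecture \cite{RW} predicts that gravitational collapse ends in a black hole determined by its mass, angular momentum and gauge charges. The Skyrme model is a classical test for it. Static black holes with a nontrivial field were found numerically in \cite{LM}, on a fixed background, and in \cite{DHS,BC}. A numerical mode analysis \cite{HDS,BC} indicates that one branch is linearly stable; see \cite{VG} for a survey. The problem considered here is whether this hair survives the nonlinear evolution.

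Hair is known rigorously to exist in other models. The Einstein--Yang--Mills black holes were constructed in \cite{SWY}, but they are unstable \cite{SZ}. The scalar hair on rotating black holes constructed in \cite{CS} comes with no stability statement. Conversely, the nonlinear convergence theorems in spherical symmetry of \cite{Ch87,DR,HS,T} have limits without hair. Relaxation of large data to a nontrivial static field is known on some fixed backgrounds, for instance in \cite{KLS}. To our knowledge, no asymptotically flat black hole with hair has previously been proved nonlinearly stable, even in spherical symmetry.
\\

We call a radius $\rho>0$ \emph{admissible} if
\begin{equation}\label{adm}
\sigma(\rho):=1-\alpha(2+\rho^{-2})>0.
\end{equation}
Then $1-2\alpha U\ge\sigma(\rho)$ for $r\ge\rho$, so that horizons in this region are nondegenerate. A \emph{profile} is a pair $(\rho,F)$, where $\rho$ is admissible and $F$ is locally Lipschitz on $[\rho,\infty)$, with $F(\infty)=0$ and $rF'\in L^2$. A profile determines a function $m$ by the linear equation
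\begin{equation}\label{massode}
m'=\alpha\Big(\frac12AaF'^2+U\Big),\qquad m(\rho)=\frac\rho2,
\end{equation}
and its \emph{mass} is $\M(\rho,F)=m(\infty)$, which is finite by Hardy's inequality. With $N(r)=\exp(-\int_r^\infty\alpha\zeta^2\,dr'/r')$, integration gives
\begin{equation}\label{formulas}
\begin{gathered}
rNA=\int_\rho^rN(1-2\alpha U)\,dr',\\
2\M(\rho,F)=\rho+\int_\rho^\infty\big(1-N(1-2\alpha U)\big)\,dr.
\end{gathered}
\end{equation}
In particular $A>0$ for $r>\rho$, and $m$ is nondecreasing. A \emph{static black hole} is a profile such that
\begin{equation}\label{static}
(NA\zeta)'=N(f-bA\zeta).
\end{equation}
It gives a solution independent of $v$, with $e^\beta=N$ and $\theta=A\zeta$. The case $F\equiv0$ is Schwarzschild, and otherwise we say that the black hole is \emph{hairy}.

We prescribe data on two null cones, as in \cite{DR}. The \emph{data} consist of a profile $(r_0,F_0)$ and a radius $R_0>r_0$, such that
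$$\|F_0\|_X:=\|rF_0'\|_{L^2}+\|rF_0'\|_{W^{1,\infty}(r_0,R_0)}+\|rF_0'\|_{W^{1,\infty}(R_0,\infty)}<\infty.$$
Let $A_0$ be given by \eqref{massode}, and let $R'(v)=\frac12A_0(R(v))$ with $R(0)=R_0$. We solve the equations in
$$\D=\{v\ge0,\ r_0\le r\le R(v)\}.$$
We require $F=F_0(r)$ and $A=A_0(r)$ on the ingoing cone $v=0$ and on the outgoing cone $r=R(v)$. On the latter we also set $\beta=0$. The sphere $(0,r_0)$ is marginally trapped, and no condition is imposed on $r=r_0$. Our first result has no smallness assumption.

\begin{thm}\label{final}
For all data, with mass $M=\M(r_0,F_0)$, the following hold:
\begin{itemize}
\item there is a unique solution in $\D$, and $F,\beta,A,\theta,\zeta$ are bounded in $W^{1,\infty}(\D)$;
\item $A(v,\cdot)$ has exactly one zero $r_h(v)$, which is nondecreasing and has a limit $r_\infty\le2M$;
\item there is a static black hole $(r_\infty,F_\infty)$, of mass at most $M$, such that as $v\to\infty$
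$$\sup_{r_\infty\le r\le R(v)}\big(|F-F_\infty|+|A-A_\infty|+|e^\beta-N_\infty|\big)\to0.$$
Moreover $F_r\to F_\infty'$ and $F_v\to0$ locally uniformly in $[r_\infty,\infty)$.
\end{itemize}
\end{thm}

For large horizons this gives a dynamical no-hair theorem.

\begin{cor}\label{bald}
If $r_0\ge\sqrt2$, then every solution converges to a Schwarzschild black hole.
\end{cor}

Small horizons behave differently. The infimum of $\M(\rho,\cdot)$ is $\rho/2$, and it is attained only at $F\equiv0$, so global minimization cannot detect hair. We therefore follow the idea of Bellazzini, Georgiev and Visciglia \cite{BGV}. For the supercritical semirelativistic NLS, they showed that a local well appears in the constrained energy when the constraint is small. Its minimizers are stable by the argument of \cite{CL}, provided that a radial global Cauchy theory is available. Here the horizon radius plays the role of the constraint. It is not conserved, but it can only increase, and this is the sign that we need.

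Fix $r_1=1/200$ and define
\begin{gather*}
\J_\rho=\inf\{\M(\rho,F):\ F(r_1)\ge\pi/2\},\\
\B_\rho=\{(\rho,F):\ F(r_1)\ge\pi/2,\ \M(\rho,F)=\J_\rho\},\\
\W=\Big\{(\rho,F):\ \M(\rho,F)<\min\Big(\frac{r_1}4,\frac\rho2+12\alpha\Big),\ F(r_1)>\frac\pi2\Big\}.
\end{gather*}
We extend each profile by a constant to the left of its horizon, and set
$$\dist\big((\rho,F),(\tilde\rho,\tilde F)\big)=|\rho-\tilde\rho|+\|r(F'-\tilde F')\|_{L^2(0,\infty)}.$$
Convergence in this distance implies convergence of $\M$, and uniform convergence of $F$, $A$ and $N$ outside the horizon. For a solution, $\hat F(v)$ denotes the function equal to $F(v,r)$ for $r_h(v)\le r\le R(v)$ and to $F_0(r)$ for $r\ge R(v)$.

\begin{definition}\label{stab}
A static black hole $(\rho,F_*)$ is \emph{asymptotically stable} if, for all $R_0>\rho$ and $K,\epsilon>0$, there is $\delta>0$ with the following property. If $\|F_0\|_X\le K$ and $\dist((r_0,F_0),(\rho,F_*))<\delta$, then
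$$\sup_{v\ge0}\dist\big((r_h(v),\hat F(v)),(\rho,F_*)\big)\le\epsilon,$$
and the solution converges, as in Theorem \ref{final}, to a static black hole at distance at most $\epsilon$ from $(\rho,F_*)$.
\end{definition}

As in \cite{BGV}, the perturbation is more regular than the norm in which it is measured. The limit is allowed to differ from $(\rho,F_*)$ because the horizon absorbs energy.

\begin{thm}\label{hair}
Let $\rho\le10^{-3}$ be admissible. Then:
\begin{itemize}
\item $\B_\rho$ is a nonempty finite set of hairy static black holes;
\item each element of $\B_\rho$ is asymptotically stable;
\item $\W$ is an open set containing $\B_\rho$, and for all data in $\W$ the final black hole is hairy.
\end{itemize}
\end{thm}

The horizon need not be present initially.

\begin{cor}\label{collapse}
Let $\rho\le10^{-3}$ be admissible. There are smooth data of finite mass on a complete future light cone, flat near its vertex and with $A>0$ everywhere, whose evolution forms a black hole that converges to a hairy static one.
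\end{cor}

Thus, within spherical symmetry, the no-hair conjecture fails for this model on an open set of data. We do not treat perturbations outside the hedgehog class, and we obtain no rate of convergence. The constants $\sqrt2$ and $10^{-3}$ are not sharp.

Several tools come from earlier work. The causal structure outside a trapped surface is as in \cite{D}, and the redshift effect is used as in \cite{DR}. Static black holes are viewed as critical points of the mass at fixed area in \cite{SW}, and \cite{HW} relates minimality to linear stability. Our Pohozaev identity is a scaling identity in the spirit of \cite{HSt}. The Appendix uses a concentrated incoming pulse, as in \cite{Ch91}.

\section{The Cauchy theory outside the horizon}

On each cone $v=\mathrm{const}$, the equations contain the ordinary differential system
\begin{equation}\label{radial}
\begin{gathered}
F_r=\frac\zeta{\sqrt a},\qquad\beta_r=\frac{\alpha\zeta^2}r,\qquad A_r=\kappa-\beta_rA,\\
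\theta_r=-\beta_r\theta+f-bA\zeta.
\end{gathered}
\end{equation}
They also give
\begin{equation}\label{timeder}
\begin{gathered}
LA=\kappa A-\frac{\alpha\theta^2}r,\qquad A_v=\frac{\alpha e^\beta}{2r}(A^2\zeta^2-\theta^2),\\
F_v=\frac{e^\beta}{2\sqrt a}(\theta-A\zeta).
\end{gathered}
\end{equation}
From the equation for $A_r$ and the definition of $L$ we obtain the commutator identity
\begin{equation}\label{comm}
(Lh)_r+\beta_rLh=L(h_r)+\kappa h_r.
\end{equation}
A \emph{ray} is an integral curve of $L$. We denote its parameter by $\tau$, so that $dr/d\tau=A$.

\subsection{Local Cauchy Theory}

For use in the Appendix, we allow an arbitrary inner radius.

\begin{prop}\label{local}
Let $0<r_*<R_0$. On $[R_0,\infty)$, let $F_0$ be as above and let $A_0>0$ satisfy the differential equation in \eqref{massode}. Let $\zeta(0,\cdot)$ be a given Lipschitz function on $[r_*,R_0]$. Then there is a solution in $\{0\le v<v_+,\ r_*\le r\le R(v)\}$, and if $v_+<\infty$ then $\zeta$ is unbounded. The solution is unique in every region $\{\tilde r(v)\le r\le R(v)\}$ which contains the past rays of its points.
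\end{prop}

\begin{proof}
Let $\bar\zeta$ be continuous, bounded and Lipschitz in $r$. Solve \eqref{radial} with $\zeta=\bar\zeta$, inward from $r=R(v)$, with the values
$$F=F_0,\qquad\beta=0,\qquad A=A_0,\qquad\theta=\sqrt a\,A_0F_0'.$$
The first equation has a bounded right side and the others are linear, so they can be solved down to $r_*$. The solutions and their $r$-derivatives are bounded in terms of $\sup|\bar\zeta|$. They are Lipschitz functions of $\bar\zeta$ in the sup norm.

With these coefficients, extended to $r<r_*$ independently of $r$, solve
\begin{equation}\label{transport}
\zeta_v+\tfrac12e^\beta A\,\zeta_r=\tfrac12e^\beta(-\kappa\zeta+f-b\theta)
\end{equation}
by characteristics, extending the initial value by a constant. The curve $r=R(v)$ is a characteristic, so no boundary value is needed. For short times the map $\bar\zeta\mapsto\zeta$ preserves a closed ball of functions that are Lipschitz in $r$. It contracts in the sup norm, since differences are estimated using only $\sup|\zeta_r|$. The same difference estimate along rays gives uniqueness. As long as $\zeta$ is bounded, the coefficients of \eqref{transport} are Lipschitz in $r$. Then $\zeta_r$ obeys a linear Gronwall inequality and the solution continues. Lipschitz continuity in $v$ follows from \eqref{transport} and \eqref{radial}.

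It remains to show that
$$E_1=\sqrt a\,LF-\theta,\qquad E_2=Lm-\alpha\big(\tfrac12\theta^2+AU\big)$$
vanish. They vanish on $r=R(v)$, where $L$ is tangent. By \eqref{comm} with $h=F$, and by \eqref{transport},
$$(\partial_r+\beta_r)(\sqrt a\,LF)=f-b\theta-bA\zeta+b\sqrt a\,LF.$$
Hence $(\partial_r+\beta_r)E_1=bE_1$, and so $E_1=0$. Next apply \eqref{comm} to $h=m$, using $rLA=A(1-A)-2Lm$ and $U_FLF=f\theta$. The terms containing $b$, $f$ and the partial derivative $U_r$ cancel, and we are left with
$$\partial_rE_2=-2\beta_rLm+\alpha\beta_r(\theta^2+2AU)=-2\beta_rE_2.$$
Therefore $E_2=0$.
\end{proof}

\subsection{The Horizon and a Strauss Type Inequality}

We apply Proposition \ref{local} with $r_*=r_0$ and $\zeta(0,\cdot)=\sqrt a\,F_0'$, and write $\sigma=\sigma(r_0)$. In this section, the constants $c,C>0$ depend only on $\alpha$, on an admissible lower bound for $r_0$, and on upper bounds for $r_0$ and $\|F_0\|_X$. In particular $M\le C$.

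\begin{lem}\label{horizon}
The function $A(v,\cdot)$ has exactly one zero $r_h(v)$, which is continuous and nondecreasing. Past rays stay in $\D$, and a ray which enters $\{A\le0\}$ does not return to $\{A>0\}$. Moreover
\begin{equation}\label{conserved}
\M(r_h(v),\hat F(v))=M.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{timeder}, $A$ is of class $C^1$. It satisfies $A_v\le(\alpha e^\beta\zeta^2/2r)A^2$ and $LA\le\kappa A$. Hence the condition $A\le0$ persists at fixed $r$ and along rays. In particular $A(v,r_0)\le0$, so past rays cannot leave through $r=r_0$. On the outer boundary $A>0$, and at any zero of $A$ we have $A_r=\kappa\ge\sigma/r>0$. This proves the claims on $r_h$. Finally, $m$ solves the equation in \eqref{massode} both on the cone $v=\mathrm{const}$ and on the initial outgoing cone. This gives \eqref{conserved}.
\end{proof}

Thus $r_0\le r_h\le2M$, and $0<m\le M$ wherever $A\ge0$. For every profile of mass $M$, and for $r\ge4M$, we have $A\ge\frac12$. By \eqref{massode} and the Cauchy--Schwarz inequality, for these $r$,
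\begin{equation}\label{strauss}
\int_r^\infty aF'^2\,dr'\le\frac4\alpha\big(M-m(r)\big),\qquad F(r)^2\le\frac{4M}{\alpha r}.
\end{equation}
The second bound is the analogue of the radial estimate of Strauss \cite{S}. Applying it to $\hat F(v)$, we find throughout the domain
\begin{equation}\label{coeff}
U\le\frac Cr,\qquad|f|\le\frac{C\sqrt U}r,\qquad0<b\le\frac1r.
\end{equation}

\subsection{Weighted Estimates Along Rays}

Where $A\le\sigma/2$ we have $\kappa\ge\sigma/(2r)$. Elsewhere $\kappa\ge-2\alpha U/r\ge-Cr^{-2}$. Hence, with $A_+=\max(A,0)$,
$$\kappa\ge cr^{-2}-CA_+r^{-2}.$$
Along a ray, $r$ first increases and then decreases, so $\int A_+r^{-2}d\tau\le1/r_0$. The kernel $k(\tau,\tau')=\exp(-\int_{\tau'}^\tau\kappa)$ is therefore at most $C\exp(-c\int_{\tau'}^\tau r^{-2})$. It follows that, on every ray,
\begin{equation}\label{kernel}
k\le C,\qquad\int^\tau\big(k+k^2\big)(\tau,\tau')\,\frac{d\tau'}{r(\tau')^2}\le C.
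\end{equation}

\begin{prop}\label{bounds}
The functions $F,\beta,A,\theta,\zeta$ and their first derivatives are bounded by $C$. Moreover $|\beta|\le C/r$.
\end{prop}

\begin{proof}
\emph{Step 1: $\zeta$ outside the horizon.} The past ray of a point with $A>0$ stays in $\{A>0\}$. On it $Lm\ge0$ and $\int Lm\,d\tau\le M$. If $A\ge\frac12$, then $U\le CLm$. If $0<A<\frac12$, then $r\le4M$. In both cases \eqref{coeff} gives
$$|f-b\theta|\le\frac Cr\sqrt{Lm}+\frac C{r^2}.$$
The Duhamel formula for $L\zeta+\kappa\zeta=f-b\theta$, the Cauchy--Schwarz inequality and \eqref{kernel} yield $|\zeta|\le C$.

\emph{Step 2: $\zeta$ inside the horizon.} Where $A\le0$ we have $r\le2M$ and $\sigma(1-A)\le r\kappa\le1-A$. Let $y=\log(1-A)\ge0$. Then
\begin{gather*}
Ly\ge\frac{\alpha\theta^2}{r(1-A)},\\
L(\zeta^2)\le-\kappa\zeta^2+\frac{C(1+\theta^2)}\kappa\le-c\zeta^2+C+C\,Ly.
\end{gather*}
A ray enters this region with $y=0$, and with $|\zeta|\le C$ by Step 1. Hence $\zeta^2\le C(1+y)$. By \eqref{radial},
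$$-y_r\le\frac{1+\alpha\zeta^2}r\le C(1+y).$$
Integrating inward from $r_h$, we obtain $y\le C$. Thus $|A|+|\zeta|\le C$ everywhere.

\emph{Step 3: $F$, $\beta$ and $\theta$.} By \eqref{strauss} and the previous steps, $|F|\le C$ and $\int_{r_0}^{R(v)}\zeta^2dr\le C$. So $|\beta|\le C/r$. The function $(e^\beta\theta)_r=e^\beta(f-bA\zeta)$ is bounded in $L^1(dr)$, because $|f|\le Cr^{-3/2}$ and $b\le1/r$. Since $\theta$ is bounded on $r=R(v)$, we get $|\theta|\le C$.

\emph{Step 4: derivatives.} The equations now show that $\kappa$, $F_r$, $\beta_r$, $A_r$, $\theta_r$, $LF$, $LA$ and $L\zeta$ are $O(r^{-1})$. Consequently the total derivatives of $b,f,\kappa$ along $\partial_r$ and along $L$ are $O(r^{-2})$, and so is $L(\beta_r)$. Applying \eqref{comm} to $\zeta$ and to $\theta$ gives
$$L(\zeta_r)+2\kappa\zeta_r=O(r^{-2}),\qquad(L\theta)_r+2\beta_rL\theta=O(r^{-2}).$$
These hold along almost every ray and almost every ingoing cone, respectively. The first equation and \eqref{kernel} bound $\zeta_r$. The second, integrated inward from $r=R(v)$, bounds $L\theta$. The $v$-derivatives of $F,A,\theta,\zeta$ are then bounded. Finally $\beta_{vr}=2\alpha\zeta\zeta_v/r$ is bounded in $L^1(dr)$, and $\beta_v=-R'\beta_r$ on $r=R(v)$. This bounds $\beta_v$.
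\end{proof}

\subsection{Global Existence}

Propositions \ref{local} and \ref{bounds}, with Lemma \ref{horizon}, prove the first two items of Theorem \ref{final}. The solution is a black hole in the usual sense. A future causal curve starting in $\{r\le r_h(v)\}$ has nonincreasing $r$. On the other hand, \eqref{formulas} gives $A\ge c(1-r_\infty/r)$ for $r>r_\infty$, so every ray in that region reaches infinity.

\section{Static black holes and convergence to the final state}

We first show that there are only finitely many static black holes with a given horizon radius. We then show that all limits of the solution are static.

\subsection{Solutions Issuing from a Horizon}

For $r>\rho$, the static equations read
\begin{equation}\label{statode}
F'=\frac\zeta{\sqrt a},\qquad A'=\kappa-\frac{\alpha\zeta^2}rA,\qquad A\zeta'=-(\kappa+bA)\zeta+f.
\end{equation}

\begin{lem}\label{ivp}
Let $\rho$ be admissible and $s\in\R$. There is a unique solution of \eqref{statode} on $(\rho,\infty)$ with $F(\rho)=s$, $A(\rho)=0$ and $\zeta$ bounded near $\rho$. For each $r>\rho$, its value at $r$ is real analytic in $s$. On $[\rho,\bar r]$ we have $|\zeta|\le C$, where $C$ depends only on $\alpha$, $\bar r$ and an admissible lower bound for $\rho$.
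\end{lem}

\begin{proof}
Given a bounded $\zeta$, define $F$ by the first equation. Let $n=\exp\int_\rho^r\alpha\zeta^2\,dr'/r'$, and define $A$ by $rnA=\int_\rho^rn(1-2\alpha U)$. The remaining equation is equivalent to
$$\zeta(r)=r\,\frac{\int_\rho^rn(f-bA\zeta)\,dr'}{\int_\rho^rn(1-2\alpha U)\,dr'}.$$
Fix a ball of $L^\infty(\rho,\rho+\eta)$. On it, $F-s$, $n-1$ and $A$ are $O(\eta)$, and their Lipschitz constants with respect to $\zeta$ are $O(\eta)$. So the right side equals the value of $rf/(1-2\alpha U)$ at $(r,F)=(\rho,s)$, up to $O(\eta)$. On a large ball it is a contraction for small $\eta$. This remains true for complex $s$ near a real value, and the fixed point is holomorphic in $s$. Beyond $\rho+\eta$ the system is regular and analytic while $A>0$.

Let $\sigma=\sigma(\rho)$ and note that $0<A<1$. Where $A\le\sigma/2$ we have $\kappa\ge\sigma/(2r)$ and $|f|\le C/r$, so $|\zeta|$ decreases when it exceeds a fixed constant. Elsewhere $|\zeta'|\le C(1+|\zeta|)$. Thus $\zeta$ is bounded on bounded intervals. The formula for $A$ then gives $A\ge c(r-\rho)$ on such intervals, and the solution is global.
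\end{proof}

Let $\Sigma_\rho$ be the set of those $s$ for which $\int_\rho^\infty(A\zeta^2+U)\,dr<\infty$. It is $\pi$-periodic. If $s\in\Sigma_\rho$, then $m$ is bounded and $F$ tends to a multiple of $\pi$. Subtracting this multiple, we obtain a static black hole. So the static black holes of radius $\rho$ correspond bijectively to $\Sigma_\rho/\pi\mathbb Z$.

\subsection{A Pohozaev Identity}

\begin{lem}\label{poho}
The masses of the static black holes of radius $\rho$ are bounded in terms of $\alpha$ and $\rho$. If $\rho\ge\sqrt2$, then the only such black hole is Schwarzschild.
\end{lem}

\begin{proof}
Let $P=\frac12A\zeta^2-U$. From \eqref{statode} and $N'=\alpha\zeta^2N/r$ we compute
$$(NP)'=-N\zeta^2\Big(\frac{1-A}{2r}+bA\Big)+N\frac{\sin^4F}{r^3}.$$
Since $P\in L^1$, we have $rP\to0$ along a sequence. Integrate the derivative of $(r-\rho)NP$, and write $x=1-\rho/r$. This gives
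\begin{multline*}
\int_\rho^\infty N\zeta^2\Big[\frac{x-A}2+xA\Big(\frac{r^2}a-\frac12\Big)\Big]dr\\
+\int_\rho^\infty N\Big[\sin^2F+\Big(\frac12-x\Big)\frac{\sin^4F}{r^2}\Big]dr=0.
\end{multline*}
We have $A\le x$, because $m\ge\rho/2$. If $\rho\ge\sqrt2$, then $a\le2r^2$. The first bracket is then nonnegative and the second is at least $\frac34\sin^2F$. Hence $F\equiv0$.

In general, let $\bar r=\max(2,2\rho)$. For $r\ge\bar r$ we have $x\ge\frac12$ and $r^2/a\ge\frac23$. So the sum of the two integrands is at least $cN(A\zeta^2+U)$. On $[\rho,\bar r]$ this sum is $O(N(\bar r))$, by Lemma \ref{ivp}. Since $N$ is nondecreasing, division by $N(\bar r)$ gives $\int_{\bar r}^\infty(A\zeta^2+U)\le C$. Together with Lemma \ref{ivp}, this bounds the mass.
\end{proof}

\subsection{Avoiding Continua of Static Solutions}

\begin{prop}\label{finite}
For each admissible $\rho$, there are only finitely many static black holes of radius $\rho$.
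\end{prop}

\begin{proof}
The set $\Sigma_\rho$ is closed, by Lemmas \ref{ivp} and \ref{poho} and Fatou's lemma. For $s\in\Sigma_\rho$ and large $r$, \eqref{strauss} gives
$$|F-F(\infty)|\le Cr^{-1/2},\qquad1-A\le\frac Cr,\qquad\int_r^\infty\zeta^2\le C,$$
uniformly in $s$. Integrating \eqref{static} from infinity, we also get $|\zeta|\le Cr^{-1/2}$.

In the time $\log r$, the system \eqref{statode} is autonomous for the vector
$$Y=\big(F-j\pi,\ \zeta,\ 1-A,\ 1/r\big),\qquad j\in\mathbb Z,$$
and it is analytic near $Y=0$. Its linearization at $0$ is
$$\dot Y_1=Y_2,\qquad\dot Y_2=2Y_1-Y_2,\qquad\dot Y_3=-Y_3,\qquad\dot Y_4=-Y_4,$$
with eigenvalues $1,-2,-1,-1$. We use the analytic stable manifold theorem \cite[Chapter 13]{CoL}. It gives a neighborhood $\mathcal O$ of $0$ and a real analytic hypersurface $W\subset\mathcal O$ with two properties. Every forward orbit contained in $\mathcal O$ lies in $W$. Every orbit starting in $W$ is $O(r^{-3/4})$, and hence has $\int(A\zeta^2+U)<\infty$.

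By the uniform bounds above, there is $\bar R$ such that $Y(r)$ is as small as we wish for all $r\ge\bar R$ and all $s\in\Sigma_\rho$, with $j\pi=F(\infty)$. This $j$ is locally constant on $\Sigma_\rho$, since $F(\bar R)$ is continuous in $s$. Thus, near any point of $\Sigma_\rho$, we have $s\in\Sigma_\rho$ if and only if $Y(\bar R)\in W$. By Lemma \ref{ivp}, this condition is the vanishing of an analytic function of $s$.

The set of accumulation points of $\Sigma_\rho$ is therefore both open and closed. It is not all of $\R$, because $s=\pi/2$ gives $F\equiv\pi/2$ and $U\ge1$. So $\Sigma_\rho$ is closed, discrete and periodic.
\end{proof}

\subsection{Avoiding Time Dependent Limits}

\begin{prop}\label{rigid}
Let $\rho$ be admissible. Consider a solution on $\R\times[\rho,\infty)$ which is bounded in $W^{1,\infty}$ and satisfies $A(v,\rho)=0$ for all $v$. Then $F$ and $A$ do not depend on $v$, and $\theta=A\zeta$.
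\end{prop}

\begin{proof}
By \eqref{timeder}, $\theta(v,\rho)=0$ and $F(v,\rho)$ is constant. Integration of \eqref{radial} gives
\begin{align*}
rA&=\int_\rho^re^{\beta(v,r')-\beta(v,r)}(1-2\alpha U)\,dr',\\
\theta&=\int_\rho^re^{\beta(v,r')-\beta(v,r)}(f-bA\zeta)\,dr'.
\end{align*}
We work on a fixed interval $[\rho,\bar r]$, where $c(r-\rho)\le A\le C(r-\rho)$. Write $\osc h(r)=\sup_vh(v,r)-\inf_vh(v,r)$, and let $D(r)=\int_\rho^r\osc\zeta$. The equations for $F_r$ and $\beta_r$, and the two formulas above, imply
\begin{equation}\label{osc}
\osc F+\osc\theta\le CD(r),\qquad\osc A\le C(r-\rho)D(r).
\end{equation}

The past ray of any point with $r>\rho$ is a graph over $(\rho,r]$. Along it, $A\,d\zeta/dr=-\kappa\zeta+f-b\theta$, and in particular $|d\zeta/dr|\le C/(r-\rho)$. Take two rays, label the functions on them by $1$ and $2$, and set $w=\zeta_1-\zeta_2$. Then
\begin{align*}
A_1w'+\kappa_1w={}&(\kappa_2-\kappa_1)\zeta_2+(f_1-b_1\theta_1)-(f_2-b_2\theta_2)\\
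&+(A_2-A_1)\zeta_2'.
\end{align*}
By \eqref{osc}, the right side is $O(D(r))$.

On a small interval $(\rho,\rho+\eta]$ we have $\kappa_1\ge c$, and $\kappa_1/A_1$ is not integrable at $\rho$. Since $w$ is bounded and $D$ is nondecreasing, the Duhamel formula from $\rho$ gives $|w(r)|\le CD(r)$ there. On $[\rho+\eta,\bar r]$ we have $A_1\ge c$, and Gronwall's lemma gives the same bound. The two rays were arbitrary, so $D'\le CD$. Since $D(\rho)=0$, we get $D\equiv0$. The conclusion follows from \eqref{osc} and \eqref{timeder}.
\end{proof}

\subsection{Conclusions}

Let $v_k\to\infty$. By Proposition \ref{bounds}, a subsequence of the translates of $(F,\beta,A,\theta,\zeta)$ by $v_k$ converges locally uniformly on $\R\times[r_0,\infty)$. The derivatives converge weakly, so the limit is a solution. Since $r_h(v)\to r_\infty$, the limit satisfies $A(v,r_\infty)=0$, and Proposition \ref{rigid} applies. The bounds \eqref{strauss} and $|\beta|\le C/r$ pass to the limit, as does $m\le M$ outside the horizon. The limit is thus a static black hole of radius $r_\infty$ and mass at most $M$, with $e^\beta=N$.

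The limit points of $F(v,r_\infty)$ as $v\to\infty$ form an interval. By Proposition \ref{finite} they form a finite set, so there is only one. By Lemma \ref{ivp} it determines the static black hole. Hence the whole solution converges locally uniformly. The convergence of $F$, $A$ and $\beta$ is uniform, because $|F|+|1-A|+|\beta|\le Cr^{-1/2}$. This proves Theorem \ref{final}. Corollary \ref{bald} follows from Lemma \ref{poho}, since $r_\infty\ge r_0$.

\section{Existence and stability of black holes with hair}

In this section $\rho\le10^{-3}$ is admissible. Then $\alpha<\rho^2\le10^{-6}$, so that
\begin{equation}\label{small}
\frac\rho2+12\alpha<\frac{r_1}4.
\end{equation}

\subsection{The Well and Its Barrier}

\begin{lem}\label{well}
(i) If a profile $(\tilde\rho,F)$ has mass less than $r_1/4$ and $F(r_1)=\pi/2$, then $\M(\tilde\rho,F)>\tilde\rho/2+12\alpha$.

(ii) There is $G\in C_c^\infty([0,\infty))$, equal to $\pi$ on $[0,r_1]$, with $\int_0^\infty(\frac12aG'^2+U)\,dr<9$. Consequently $\J_\rho<\rho/2+9\alpha$.
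\end{lem}

\begin{proof}
(i) For $r\ge r_1$ we have $A\ge\frac12$. With $z=\cos F$, \eqref{massode} gives
$$\M(\tilde\rho,F)-\frac{\tilde\rho}2\ge\frac\alpha2\int_{r_1}^{2r_1}\Big(z'^2+\frac{(1-z^2)^2}{r^2}\Big)dr.$$
If $\int_{r_1}^{2r_1}z'^2\ge1/(2r_1)$, the right side is at least $\alpha/(4r_1)$. Otherwise $z^2\le\frac12$ on this interval, since $z(r_1)=0$. The right side is then at least $\alpha/(16r_1)=12.5\,\alpha$.

(ii) Take the continuous function equal to $\pi$ on $[0,1/100]$, affine on $[1/100,1]$, and zero afterwards. Let $\ell=0.99$. Using $\int_0^\infty t^{-2}\sin^4t\,dt=\pi/4$, its integral is at most
$$\frac{\pi^2}{6\ell^2}+\frac{\pi^2}{2\ell}+\frac\ell2+\frac{\pi^2}{8\ell}<8.5.$$
Mollification gives $G$. The bound on $\J_\rho$ follows from \eqref{massode} and $A\le1$.
\end{proof}

The set $\W$ is open, since $\M$ and $F(r_1)$ are continuous. By \eqref{small} and Lemma \ref{well}, it contains every profile $(\rho,F)$ with $F(r_1)\ge\pi/2$ and mass less than $\rho/2+12\alpha$. In particular it contains $\B_\rho$.

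\begin{prop}\label{invariant}
If $(r_0,F_0)\in\W$, then $(r_h(v),\hat F(v))\in\W$ for all $v$, and $(r_\infty,F_\infty)\in\W$.
\end{prop}

\begin{proof}
The inequality on the mass persists, by \eqref{conserved} and $r_h(v)\ge r_0$. By Lemma \ref{well}(i), the continuous function $\hat F(v)(r_1)$ never equals $\pi/2$. The limit has mass at most $M$, radius at least $r_0$, and $F_\infty(r_1)\ge\pi/2$. Lemma \ref{well}(i) makes the last inequality strict.
\end{proof}

\subsection{Compactness of Minimizing Sequences}

\begin{prop}\label{compact}
Let $(\rho_k,F_k)$ be profiles such that
$$\liminf\rho_k\ge\rho,\qquad F_k(r_1)\ge\frac\pi2,\qquad\limsup\M(\rho_k,F_k)\le\J_\rho.$$
Assume that the functions $F_k'$ are uniformly bounded on bounded sets. Then a subsequence converges, in the distance $\dist$, to an element of $\B_\rho$.
\end{prop}

\begin{proof}
We pass to subsequences freely. We have $\rho_k\to\rho'\in[\rho,r_1/2)$. By \eqref{strauss} and Ascoli's theorem, $F_k\to F$ uniformly and $rF_k'\rightharpoonup rF'$ in $L^2$. The pair $(\rho,F)$ is a profile with $F(r_1)\ge\pi/2$. The monotone functions $N_k$ converge pointwise to some $\tilde N$, and $\tilde N\le N$ by weak lower semicontinuity.

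The integrand in the formula \eqref{formulas} for the mass is nonnegative. Fatou's lemma gives
\begin{align*}
2\J_\rho&\ge2\liminf\M(\rho_k,F_k)\ge\rho'+\int_{\rho'}^\infty\big(1-\tilde N(1-2\alpha U)\big)\\
&=2\M(\rho,F)+\int_\rho^{\rho'}N(1-2\alpha U)+\int_{\rho'}^\infty(N-\tilde N)(1-2\alpha U).
\end{align*}
Now $\M(\rho,F)\ge\J_\rho$, $N>0$ and $1-2\alpha U\ge\sigma(\rho)>0$. Therefore $\rho'=\rho$, $\tilde N=N$ almost everywhere, $(\rho,F)\in\B_\rho$, and the masses converge.

The identity $\tilde N=N$ says that the $L^2(r,\infty)$ norms of the weakly convergent sequence $\zeta_k/\sqrt{r'}$ converge to the norm of its limit, for almost every $r>\rho$. With the uniform bound near $\rho$, it follows that $F_k'\to F'$ in $L^2$ on bounded sets. By \eqref{massode}, $m_k(r)\to m(r)$ for each $r>\rho$. Since the masses converge, the first inequality in \eqref{strauss} shows that the tails of $\int r^2F_k'^2$ are uniformly small.
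\end{proof}

\subsection{Conclusions}

\emph{Existence.} We use the evolution to regularize a minimizing sequence. By density and the openness of $\W$, there are $F_k\in C_c^\infty([\rho,\infty))$ with $(\rho,F_k)\in\W$ and $\M(\rho,F_k)\to\J_\rho$. Take them as data. By Theorem \ref{final} and Proposition \ref{invariant}, their final states are static black holes in $\W$, of radius at least $\rho$ and mass at most $\J_\rho+o(1)$. By Lemma \ref{ivp}, the derivatives of these final states are uniformly bounded on bounded sets. Proposition \ref{compact} shows that $\B_\rho\ne\emptyset$.

\emph{The minimizers are static.} Let $(\rho,F)\in\B_\rho$. Since $F(r_1)>\pi/2$, we may vary $F$ in any direction $h\in C_c^\infty(\rho,\infty)$. Linearizing \eqref{massode}, with integrating factor $N$, gives
$$0=\int_\rho^\infty N\Big(AaF'h'+\big(\tfrac12Aa_FF'^2+U_F\big)h\Big)dr.$$
Since $NAaF'=\sqrt a\,NA\zeta$ and $(\sqrt a)'=b\sqrt a+a_FF'/(2\sqrt a)$, this is \eqref{static}. Thus $\B_\rho$ consists of static black holes. They are hairy because $F(r_1)>\pi/2$, and there are finitely many by Proposition \ref{finite}.

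\emph{Stability.} Let $(\rho,F_*)\in\B_\rho$, and fix $R_0$ and $K$. We may assume that $\epsilon$ is smaller than the distance from $(\rho,F_*)$ to the other elements of $\B_\rho$. Suppose that the bound in Definition \ref{stab} fails. Then there is a sequence of data with $\|F_{0,k}\|_X\le K$, converging to $(\rho,F_*)$, whose solutions leave the ball of radius $\epsilon$. The curve $v\mapsto(r_h(v),\hat F(v))$ is continuous. So at some time $v_k$, the profile of the $k$-th solution is at distance exactly $\epsilon$ from $(\rho,F_*)$.

These profiles satisfy the assumptions of Proposition \ref{compact}. Their radii are at least $r_{0,k}$, which tends to $\rho$. Their masses tend to $\J_\rho$, by \eqref{conserved}. They belong to $\W$ for large $k$, by Proposition \ref{invariant}. Their derivatives are uniformly bounded, by Proposition \ref{bounds} and $\|F_{0,k}\|_X\le K$. We obtain an element of $\B_\rho$ at distance $\epsilon$ from $(\rho,F_*)$, which is a contradiction.

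By Theorem \ref{final}, the solution converges to a static black hole. This limit lies within distance $\epsilon$ of $(\rho,F_*)$, by weak lower semicontinuity of the norm. The last item of Theorem \ref{hair} follows from Proposition \ref{invariant}, and the proof is complete.

\section{Appendix}

We prove Corollary \ref{collapse}. Let $G$ be as in Lemma \ref{well}, and choose $h\in C_c^\infty(0,1)$ with $2\alpha\rho\int h'^2=\log2$. On a future light cone, parametrized by $r\ge0$, we prescribe
$$F_0(r)=G(r)+\sqrt\delta\,h\Big(\frac{r-2\rho}\delta\Big),\qquad m_0(0)=0,$$
and determine $m_0$ by the differential equation in \eqref{massode}. Below $\delta\to0$, and constants do not depend on $\delta$.

For $r\le2\rho$ we have $F_0=\pi$, which describes a constant map, and $A_0=1$. The integral of $\alpha aF_0'^2/r$ over $[2\rho,2\rho+\delta]$ is $\log2+o(1)$. Hence $A_0\ge\frac13$ on this interval, and
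$$A_0(2\rho+\delta)=\frac12+o(1),\qquad m_0(2\rho+\delta)=\frac\rho2+o(1).$$
For larger $r$, the function $A_0$ cannot have a first zero, since its derivative there would be $\kappa>0$. So $A_0>0$ everywhere. By Lemma \ref{well}(ii), the total mass satisfies $M\le\rho/2+9\alpha+o(1)$.

Normalize $v$ so that $R(0)=2\rho$. For $v\le0$ the solution is Minkowski space with $F=\pi$. For $v\ge0$, apply Proposition \ref{local} with $r_*=\rho/2$ and $\zeta(0,\cdot)=0$. Let $v_1\le6\delta$ be the time at which $R(v_1)=2\rho+\delta$. As long as $v\le v_1$ and $|\zeta|\le1$, the system \eqref{radial} shows that $F,\beta,A$ are bounded and that $|\theta|\le C\delta^{-1/2}$. Then \eqref{transport} gives
$$|\zeta|\le Cv\delta^{-1/2}\le C\delta^{1/2}.$$
By continuity, the solution exists and obeys this bound up to $v=v_1$. It is determined by the data in a region $r\ge\rho/2+Cv$, because the rays have bounded speed.

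On the cone $v=v_1$ we now have $F=\pi+O(\delta^{1/2})$ and $m_r=O(\delta)$. Therefore $A(v_1,r)=1-\rho/r+o(1)$, and the largest zero $r_0$ of $A(v_1,\cdot)$ equals $\rho+o(1)$. For small $\delta$ this radius is admissible. The function $F(v_1,\cdot)$ on $[r_0,R(v_1)]$, continued by $F_0$, defines data of mass $M$ with value $\pi$ at $r_1$. By \eqref{small}, these data belong to $\W$ when $\delta$ is small. Theorems \ref{final} and \ref{hair} continue the solution to $\{v\ge v_1,\ r_0\le r\le R(v)\}$, where it converges to a hairy static black hole.

The part of the strip $0\le v\le v_1$ that we have left undetermined has $r\le\rho/2+C\delta$. Causal curves from it meet the cone $v=v_1$ only in $r<r_0$, behind a marginally trapped sphere. The region constructed above therefore contains the whole exterior of the black hole. \qed

\end{document}
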